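\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cont}{\mathfrak c}
\newcommand{\F}{\mathbb F}
\newcommand{\rarrow}{\longrightarrow}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Automatic continuity for compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every homomorphism from the compact group
$\prod_{n\ge5}\Alt(n)$ to a separable topological group is continuous.
This answers the question whether an infinite compact group can have
the automatic continuity property. We then determine which products of
finite groups with a bounded number of generators have the property,
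and do the same for finitely generated profinite groups with a
countable dense normal subgroup. The method resembles
Positselski's proof that contramodule morphisms over a finitely
generated pro-$p$-group can be recognized by abstract algebra alone.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{{}}
Some topological groups cannot be mapped discontinuously into anything
small. A topological group $G$ has the \emph{automatic continuity
property} if every homomorphism from $G$ to a separable topological
group is continuous. It is enough to test this on Polish targets.

The property is known for many large Polish groups. Among them are the
groups with ample generics, such as the symmetric group of a countable
set~\cite{KR}, the group of homeomorphisms of the line~\cite{RS}, the
unitary group of a separable Hilbert space~\cite{Tsa}, and the
homeomorphism groups of compact manifolds~\cite{Man}. See~\cite{Ros}
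for a survey.

\subsection{{}}
The familiar compact groups behave differently. The circle and the
group of $p$-adic integers have discontinuous characters. A countable
power of a nontrivial finite group maps onto that group along any
nonprincipal ultrafilter. The groups $\SL_n(\mathbb Z_p)$ have
discontinuous representations over~$\mathbb C$.

Positive results were available for special targets. By a theorem of
Nikolov and Segal~\cite{NS1}, which extends an argument of Serre for
pro-$p$-groups, homomorphisms from a finitely generated profinite group
to finite groups are continuous. Continuing his work with Saxl and
Shelah~\cite{SST}, Thomas~\cite{Tho} determined the products of finite
simple groups in which all subgroups of index less than the continuum
are open. This settles the case of homomorphisms from such products
to the symmetric group of a countable set.

Thomas and Zapletal~\cite{TZ} pointed out that no infinite compact
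Polish group with the automatic continuity property was known, and
asked whether a suitable product of finite groups has it. They also
showed that ultrafilters obstruct, in such products, the Steinhaus
property of~\cite{RS}, which is the usual route to automatic
continuity. We are not aware of any later example. In this paper we
answer the question in the affirmative.

\subsection{{}}\label{model}
There is an analogous theorem about modules. Let $H$ be a finitely generated
pro-$p$-group and $k$ a field of characteristic~$p$. An
$H$-contramodule over~$k$ is a module in which certain infinite sums
are defined. Positselski's full-and-faithfulness theorem~\cite{Pos}
says that a linear map of $H$-contramodules that commutes with a dense
subgroup of $H$ automatically respects the infinite sums.

His proof has three parts. The failure of the map to be a morphism is
recorded in a single contramodule. The augmentation submodule, which is
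defined by infinite sums, is shown to consist of sums of \emph{bounded
length}, so that abstract maps respect it. Finally a \emph{Nakayama
lemma} makes the failure vanish.

Our argument for groups has a similar shape; contramodules themselves do not
appear in the proofs. The failure of continuity is recorded in a closed
subgroup of the target. Products of commutators of bounded length take
the place of sums of bounded length. The outcome is the following
criterion (Theorem~\ref{criterion}). \emph{A compact metrizable group
$G$ with a countable dense normal subgroup $F$ has the automatic
continuity property if and only if the abstract group $G/F$ has no
nontrivial homomorphisms to Polish groups.}

\subsection{{}}
To apply the criterion one has to show that the kernel $N$ of a
homomorphism from $G/F$ to a Polish group is everything. This is done
in two steps. A second countable group has no room for uncountably many
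pairwise commuting nonabelian subgroups, and this forces $N$ to contain
an element that is large in all the simple quotients. Then a Nakayama
lemma for normal subgroups shows that $N$ is the whole group.

For products of alternating groups both steps are elementary, and
Theorem~\ref{alternating} gives the example
$$
 G=\prod\nolimits_{n\ge5}\Alt(n).
$$
In fact, every homomorphism from this group to a topological group of
density less than the continuum is continuous. We call this the
\emph{strong} automatic continuity property. It implies that all
subgroups of index less than the continuum are open.

\subsection{{}}\label{rank}
Define the \emph{rank} of a finite simple group to be $n$ for
$\Alt(n)$, the untwisted Lie rank for a group of Lie type, and~$1$ for
all the other simple groups, including the cyclic ones. For the
finitely many groups that receive two values, take either.

Let $G_1$, $G_2$,~\dots\ be finite groups with a bounded number of
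generators. We prove that $\prod_jG_j$ has the automatic continuity
property if and only if, for every~$r$, only finitely many of the $G_j$
have a simple quotient of rank at most~$r$ (Theorem~\ref{products}). In
particular, a product of finite simple groups has the property exactly
when the ranks tend to infinity. Theorem~\ref{finitely-generated} is
a similar classification for finitely generated profinite groups with
a countable dense normal subgroup. Both theorems use the classification
of finite simple groups, directly and through results of Liebeck and
Shalev~\cite{LS} and of Nikolov and Segal~\cite{NS2}.

\subsection{{}}
Several of our tools are borrowed. The subgroup that measures
discontinuity is the analogue of the separating space of a linear
operator~\cite{Sin}. Lemma~\ref{pairs} is a topological form of an
observation of McKenzie~\cite{McK} about symmetric groups. The
discontinuous homomorphisms of Lemma~\ref{bounded-rank} are well known;
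cf.~\cite{Tho,Kal,TZ}. The use of~\cite{LS} to study abstract normal
subgroups of products of simple groups follows~\cite{NS2}.

\section{The Defect of Continuity}

\subsection{Conventions}\label{conventions}
All topological groups are Hausdorff. Homomorphisms are not assumed to
be continuous. We write $[a,b]=aba^{-1}b^{-1}$ and
$\cont=2^{\aleph_0}$, and denote the abstract commutator subgroup of
$G$ by~$G'$.

We will use the following standard facts. For an infinite
cardinal~$\kappa$, a topological group of density at most~$\kappa$
embeds as a topological subgroup into a product of groups of weight at
most~$\kappa$. This is a consequence of Guran's theorem;
see~\cite[Sections~3.4 and~5.1]{AT}. A second countable group embeds
into a Polish group. So continuity of homomorphisms to separable groups
can indeed be tested on Polish groups. The quotient of a Polish group by
a closed normal subgroup is Polish, and a continuous surjective
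homomorphism of Polish groups is open~\cite[Chapter~2]{Gao}.

\subsection{The criterion}

\begin{thm}\label{criterion}
Let $G$ be a compact metrizable group and $F\subset G$ a countable
normal subgroup.

\textup{(a)} If every homomorphism from $G/F$ to a Polish group is
trivial, then $G$ has the automatic continuity property. The converse
holds when $F$ is dense.

\textup{(b)} If every homomorphism from $G/F$ to a topological group of
weight less than\/~$\cont$ is trivial, then $G$ has the strong
automatic continuity property.
\end{thm}

\begin{proof}
Part~(a): the converse holds because a continuous homomorphism that is
trivial on a dense subgroup is trivial. For the direct assertion, let
$\phi\colon G\rarrow H$ be a homomorphism to a Polish group. Put
$s(g)=(g,\phi(g))$, and let $\Gamma$ be the closure of $s(G)$ in
$G\times H$. Then $\Gamma$ is a Polish group, and the projection
$q\colon\Gamma\rarrow G$ is continuous and surjective, hence open. Its
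kernel $\Sigma$ is the defect of continuity of~$\phi$.

First we show that $s(F)$ is dense in~$\Gamma$. Its closure $L$ is
normalized by the dense subgroup $s(G)$, so $L$ is normal in~$\Gamma$.
The homomorphism $G\rarrow\Gamma/L$ induced by~$s$ is trivial on~$F$,
hence trivial. Since its image is dense, $L=\Gamma$.

Next we show that $\Sigma$ is central in~$\Gamma$. An element $f\in F$
has countably many conjugates. So its centralizer in $G$ is a closed
subgroup of countable index, which is open by the Baire theorem. Any
$\sigma\in\Sigma$ is the limit of a sequence $s(g_n)$ with $g_n\to1$.
The elements $g_n$ commute with~$f$ for large~$n$, so $\sigma$ commutes
with~$s(f)$. As $s(F)$ is dense, $\sigma$ is central.

Consequently, the commutator map $\Gamma\times\Gamma\rarrow\Gamma$ is
constant on the fibers of the open surjection $q\times q$. It therefore
descends to a continuous map $G\times G\rarrow\Gamma$, which takes
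$(g,h)$ to $[s(g),s(h)]=s([g,h])$. Thus
\begin{equation}\label{commutator-continuous}
 (g,h)\longmapsto\phi([g,h])\quad\text{is continuous on $G\times G$.}
\end{equation}

It remains to bound the length. The abelian group $G/FG'$ has no
nontrivial homomorphisms to the circle, so $G=FG'$. Let $W_n$ be the
image of the map
$$
 w_n\colon G^{2n}\rarrow G,\qquad
 (g_1,h_1,\dots,g_n,h_n)\longmapsto[g_1,h_1]\dotsm[g_n,h_n].
$$
The compact sets $fW_n$, where $f\in F$ and $n\ge1$, cover~$G$. By the
Baire theorem, some $W_n$ has an interior point. The surjection
$w_n\colon G^{2n}\rarrow W_n$ is a continuous map of compact spaces,
hence a quotient map, and $\phi\circ w_n$ is continuous
by~\eqref{commutator-continuous}. So the restriction of~$\phi$ to $W_n$
is continuous. Then $\phi$ is continuous at an interior point of~$W_n$,
and therefore everywhere.

Part~(b): let $\phi\colon G\rarrow H$ be a homomorphism to a group of
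density less than~$\cont$. By Section~\ref{conventions}, we may assume
that $H$ has weight less than~$\cont$. We may also assume that
$\phi(G)$ is dense in~$H$. The closure $L$ of $\phi(F)$ is then a
normal subgroup, and the group $H/L$ has weight less than~$\cont$. By
hypothesis, the map $G\rarrow H/L$ is trivial, so $H=L$. Thus $H$ is
separable, and $\phi$ is continuous by part~(a).
\end{proof}

\subsection{Commuting pairs}

\begin{lem}\label{pairs}
Let $G$ be a group, $F\subset G$ a normal subgroup, and $a_x$,
$b_x\in G$ elements indexed by the real numbers $x\in[0,1)$. Suppose
that
$$
 [a_y,b_x]\in F\qquad\text{for all\/ $x\ne y$.}
$$
Let $\psi$ be a homomorphism from $G$ to a topological group $H$ of
weight less than\/~$\cont$ such that $\psi(F)=1$. Then
$\psi([a_x,b_x])=1$ for some~$x$.
\end{lem}

\begin{proof}
Suppose not, and fix a base of the topology of $H$ of cardinality less
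than~$\cont$. For every~$x$, the centralizer of $\psi(b_x)$ is a closed
set that does not contain $\psi(a_x)$. Choose a basic neighborhood
$U_x$ of $\psi(a_x)$ disjoint from this centralizer. For $y\ne x$, the
element $\psi(a_y)$ lies in the centralizer, so it belongs to $U_y$ but
not to~$U_x$. Hence the sets $U_x$ are pairwise distinct, which is
impossible.
\end{proof}

Our families will be constructed as follows. For an integer $k\ge1$ and
$x\in[0,1)$, put
\begin{equation}\label{digits}
 \langle x,k\rangle=\lfloor kx\rfloor+1\in\{1,\dots,k\}.
\end{equation}
If $x\ne y$, then $\langle x,k\rangle\ne\langle y,k\rangle$ for all
sufficiently large~$k$.

\section{Alternating Groups}

\subsection{Conjugates of an involution}

\begin{lem}\label{involution}
Let $n\ge6$, and let $c\in\Alt(n)$ be a product of $t$ disjoint
transpositions, where $t>n/8$. Then every element of\/ $\Alt(n)$ is a
product of exactly $32$ conjugates of~$c$.
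\end{lem}

\begin{proof}
The number $t$ is even. Since $c$ commutes with a transposition, all
products of $t$ disjoint transpositions are conjugate to~$c$ in
$\Alt(n)$.

Let $u$ be a product of $2e$ disjoint transpositions, where
$0\le2e\le t$. Group them in pairs and apply the identity
$(14)(23)=(12)(34)\cdot(13)(24)$ to each pair. Then adjoin to both
factors the same $t-2e$ disjoint transpositions of points fixed by~$u$;
there is room for them, as $2t\le n$. This expresses $u$ as a product
of two conjugates of~$c$.

Any $u\in\Alt(n)$ with $u^2=1$ consists of an even number, less
than~$4t$, of disjoint transpositions. So it is a product of four
elements of the kind just considered, and of eight conjugates of~$c$.

Finally, any $g\in\Alt(n)$ can be written as $g=uv$ with $u$,
$v\in\Sym(n)$ and $u^2=v^2=1$. If $u$ and $v$ are odd, write
$u=u_0\tau$ and $v=\tau'v_0$, where $\tau$ and $\tau'$ are
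transpositions occurring in $u$ and~$v$. Choose a transposition $\rho$
disjoint from both of them. Then $g=u_0\,(\tau\rho)\,(\rho\tau')\,v_0$.
In either case, $g$ is a product of four even permutations whose
squares are trivial.
\end{proof}

\subsection{The first examples}

\begin{thm}\label{alternating}
Let $n_1$, $n_2$,~\dots\ be positive integers tending to infinity. Then
the compact group $G=\prod_j\Alt(n_j)$ has the strong automatic
continuity property.
\end{thm}

\begin{proof}
Let $F\subset G$ be the subgroup of elements of finite support. We
verify the hypothesis of Theorem~\ref{criterion}(b). It only concerns
$G/F$, so we may discard finitely many factors and assume $n_j\ge6$.

Put $a=(123)$ and $b=(12)(34)$ in $\Alt(4)$. The commutator $[a,b]$ is
an involution without fixed points. Define $k_j$ by
$4^{k_j}\le n_j<4^{k_j+1}$, and identify the set $\{1,2,3,4\}^{k_j}$
with a subset of $\{1,\dots,n_j\}$. For $1\le i\le k_j$, let $\Alt(4)$
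act on the $i$-th coordinate of this subset and fix the remaining
points. As $\Alt(4)$ has no subgroup of index two, this is a
homomorphism $\iota_{j,i}\colon\Alt(4)\rarrow\Alt(n_j)$. For fixed~$j$
and different~$i$, the images commute. The element $\iota_{j,i}([a,b])$
is a product of $4^{k_j}/2>n_j/8$ disjoint transpositions.

Using the notation~\eqref{digits}, set
$$
 a_x=\bigl(\iota_{j,\langle x,k_j\rangle}(a)\bigr)_j,\qquad
 b_x=\bigl(\iota_{j,\langle x,k_j\rangle}(b)\bigr)_j.
$$
Since $k_j\to\infty$, we have $[a_y,b_x]\in F$ for $x\ne y$. Let $\psi$
be a homomorphism from $G$ to a group of weight less than~$\cont$ with
$\psi(F)=1$. By Lemma~\ref{pairs}, its kernel contains $[a_x,b_x]$ for
some~$x$. By Lemma~\ref{involution}, applied in every factor, each
element of $G$ is a product of $32$ conjugates of $[a_x,b_x]$. Hence
$\psi$ is trivial.
\end{proof}

\section{Products of Finite Groups}

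\subsection{Results on finite groups}
We will need two deep theorems. The first one is
\cite[Theorem~1.1]{LS}.

\begin{thm}[Liebeck--Shalev]\label{liebeck-shalev}
There is a constant $\lambda$ with the following property. If $C$ is a
nontrivial conjugacy class in a finite nonabelian simple group~$S$,
then $C^m=S$ for every integer $m\ge\lambda\log|S|/\log|C|$.
\end{thm}

For a finite or profinite group~$G$, denote by $G_0$ the intersection
of all the open normal subgroups $T$ such that $G/T$ is almost simple
(and put $G_0=G$ if there are none). The next result, taken
from~\cite[Theorems~1.1, 1.2, and~1.7]{NS2}, is the Nakayama lemma of
our story. The subgroup $G'\cap G_0$ plays the part of the augmentation
submodule.

\begin{thm}[Nikolov--Segal]\label{nikolov-segal}
\textup{(a)} Let $G$ be a finite $d$-generated group, and suppose that
$G=G_0\langle y_1,\dots,y_r\rangle=G'\langle y_1,\dots,y_r\rangle$.
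Then $G$ is generated by $f_0$ conjugates of each of the
elements~$y_i$, where $f_0$ depends only on $r$ and~$d$.

\textup{(b)} Let $z_1$, \dots,~$z_r$ be a symmetric generating set of a
finite group~$G$. Then every element of $G'$ is a product of $f_1$
elements of the form $[g_1,z_1]\dotsm[g_r,z_r]$ with $g_i\in G$, where
$f_1$ depends only on~$r$.

\textup{(c)} Let $G$ be a finitely generated profinite group and
$N\subset G$ an abstract normal subgroup. If $NG'=NG_0=G$, then $N=G$.
\end{thm}

It follows from part~(b) by compactness that $G'$ is closed in any
finitely generated profinite group~$G$. We will also use the strong
form of the Schreier conjecture: the outer automorphism group of a
finite nonabelian simple group is solvable of derived length at
most~$3$ (see~\cite{NS2}).

\subsection{Commuting pairs in finite groups}
The commuting copies of $\Alt(4)$ used above need not lift along a
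surjection of finite groups. We replace them by groups of pairwise
coprime prime power orders, which do.

Let $p_1<p_2<\dotsb$ be the odd primes. For every~$i$, choose a
nonabelian group $D_i$ of order~$p_i^3$ and two elements $\alpha_i$,
$\beta_i\in D_i$ that do not commute. Their commutator $\gamma_i$ has
order~$p_i$. Put $D(k)=D_1\times\dots\times D_k$.

\begin{lem}\label{simple}
There are an integer $M$ and integers $1<r(1)<r(2)<\dotsb$ with the
following property. For every finite simple group $S$ of rank at least
$r(k)$, there is a homomorphism $\iota\colon D(k)\rarrow S$ such that,
for each $i\le k$, every element of $S$ is a product of exactly $M$
conjugates of $\iota(\gamma_i)$.
\end{lem}

\begin{proof}
For $m\ge|D(k)|$, let $D(k)$ act freely on a subset of $\{1,\dots,m\}$
with more than $m/2$ elements and fix the other points. Since $D(k)$
has odd order, this defines a homomorphism $D(k)\rarrow\Alt(m)$. Fix
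$i\le k$, and denote the image of $\gamma_i$ by~$x$. Choosing
$(p_i-1)/2$ alternate points in each nontrivial cycle of~$x$, we obtain
a set $T$ such that
$$
 T\cap x(T)=\varnothing\qquad\text{and}\qquad t=|T|\ge m/6.
$$

A simple group of sufficiently large rank is alternating or classical.
By Theorem~\ref{liebeck-shalev}, it suffices to construct $\iota$ in
such a way that the conjugacy class $C$ of $\iota(\gamma_i)$ satisfies
$\log|C|\ge\log|S|/400$ once the rank is large enough in terms of~$k$.

Let $S=\Alt(m)$. If $u\in\Alt(T)$ commutes with~$x$, then
$xu(v)=ux(v)=x(v)$ for all $v\in T$, so $u=1$. Hence $|C|\ge t!/2$, and
$\log|C|\ge\log|S|/7$ for large~$m$.

Let $S$ be a classical group whose natural module has dimension~$N$
over the field~$\F_Q$; so $|S|\le Q^{N^2}$. Put $m=N$ in the linear
case, and let $m\ge N/2-1$ be the Witt index in the other cases. There
is a homomorphism $\SL_m(\F_Q)\rarrow S$ whose kernel consists of
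scalars. Outside of the linear case, it comes from the action of the
perfect group $\SL_m(\F_Q)$ on two opposite maximal totally singular
subspaces~\cite[Chapters~2 and~4]{KL}. Define $\iota$ as the
composition
$$
 D(k)\rarrow\Alt(m)\rarrow\SL_m(\F_Q)\rarrow S,
$$
where the middle map takes a permutation to its matrix.

Let $V_T$ be the span of the basis vectors indexed by~$T$. Consider the
matrices $u$ that are upper unitriangular on $V_T$ and fix the other
basis vectors. They form a group of order $Q^{t(t-1)/2}$. If the image
of $u$ in $S$ commutes with that of~$x$, then $ux=\mu\,xu$ for a
scalar~$\mu$. For $v\in V_T$ we get $xv=uxv=\mu\,xuv$. So $u$ acts on
$V_T$ as a scalar, and $u=1$. Thus $|C|\ge Q^{t(t-1)/2}$. For large $N$
we have $t\ge N/13$ and $t(t-1)/2\ge N^2/400$, as required.
\end{proof}

\begin{prop}\label{lifting}
Let $\pi\colon E\rarrow P$ be a surjective homomorphism from a finite
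group to a direct product of simple groups of rank at least~$r(k)$.
Then there are elements $a_i$, $b_i\in E$, $1\le i\le k$, such that

\textup{(i)} $[a_{i'},b_i]=1$ for $i'\ne i$;

\textup{(ii)} for each~$i$, every element of $P$ is a product of
exactly $M$ conjugates of $\pi([a_i,b_i])$.
\end{prop}

\begin{proof}
Let $\iota\colon D(k)\rarrow P$ be the homomorphism whose components
are given by Lemma~\ref{simple}. Choose a minimal subgroup
$\widetilde D\subset E$ among those that map onto $\iota(D(k))$. By
minimality, $\widetilde D\cap\ker\pi$ lies in every maximal subgroup
of~$\widetilde D$. So the quotient of $\widetilde D$ by its Frattini
subgroup is nilpotent, and hence so is~$\widetilde D$.

The Sylow $p_i$-subgroup of $\widetilde D$ maps onto $\iota(D_i)$.
Choose in it preimages $a_i$ and $b_i$ of $\iota(\alpha_i)$ and
$\iota(\beta_i)$. Then (i) holds because different Sylow subgroups of a
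nilpotent group commute, and (ii) holds by Lemma~\ref{simple}.
\end{proof}

\subsection{Bounded rank}

\begin{lem}\label{bounded-rank}
Let $S_1$, $S_2$,~\dots\ be an infinite sequence of finite simple
groups of bounded rank. Then $\prod_jS_j$ has a discontinuous
homomorphism to a Polish group.
\end{lem}

\begin{proof}
There are an integer $e$ and finite fields $K_j$ such that $S_j$ embeds
into $\GL_e(K_j)$. Let $K$ be a nonprincipal ultraproduct of the
fields~$K_j$. The resulting homomorphism $\prod_jS_j\rarrow\GL_e(K)$ is
nontrivial, but it is trivial on the dense subgroup of elements of
finite support. Since $|K|\le\cont$, the field $K$ embeds into
$\mathbb C$ or into the completed algebraic closure of $\F_p((z))$ for
some~$p$. These are separable complete valued fields, so their general
linear groups are Polish.
\end{proof}

\subsection{The classification}

\begin{thm}\label{products}
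Let $d\ge1$, and let $G_1$, $G_2$,~\dots\ be finite $d$-generated
groups. The following conditions on $G=\prod_jG_j$ are equivalent:

\textup{(1)} $G$ has the strong automatic continuity property;

\textup{(2)} $G$ has the automatic continuity property;

\textup{(3)} for every~$r$, only finitely many of the groups $G_j$ have
a simple quotient of rank at most~$r$.
\end{thm}

\begin{proof}
The implication (1)\,$\Rightarrow$\,(2) is obvious. If (3) fails, then
$G$ has a quotient as in Lemma~\ref{bounded-rank}, so (2) fails.

Assume~(3), and let $F$ be the subgroup of elements of finite support.
We check the hypothesis of Theorem~\ref{criterion}(b). After discarding
finitely many factors, we can choose integers $k_j\ge1$ tending to
infinity such that all the simple quotients of $G_j$ have rank at least
$r(k_j)$. In particular, $G_j$ is perfect. By the Schreier conjecture,
its almost simple quotients are simple. So $P_j=G_j/(G_j)_0$ is a
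direct product of simple groups of rank at least $r(k_j)$.

Let $a_{j,i}$, $b_{j,i}\in G_j$, $1\le i\le k_j$, be the elements that
Proposition~\ref{lifting} provides for the surjection $G_j\rarrow P_j$.
Put
$$
 a_x=\bigl(a_{j,\langle x,k_j\rangle}\bigr)_j,\qquad
 b_x=\bigl(b_{j,\langle x,k_j\rangle}\bigr)_j.
$$
Then $[a_y,b_x]\in F$ for $x\ne y$. Let $N\supset F$ be the kernel of a
homomorphism from $G$ to a group of weight less than~$\cont$. By
Lemma~\ref{pairs}, we have $[a_x,b_x]\in N$ for some~$x$. By
Proposition~\ref{lifting}(ii), it follows that $N$ maps onto
$\prod_jP_j$.

Hence there are elements $y_1$, \dots, $y_d\in N$ whose $j$-th
components generate $G_j$ modulo $(G_j)_0$ for every~$j$. Apply
Theorem~\ref{nikolov-segal}(a) in each of the perfect groups~$G_j$. As
$f_0$ does not depend on~$j$, we obtain finitely many conjugates $z_1$,
\dots,~$z_r$ of the elements $y_i^{\pm1}$ whose $j$-th components form
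a symmetric generating set of $G_j$ for every~$j$. Now apply
Theorem~\ref{nikolov-segal}(b) in each factor. As $f_1$ does not depend
on~$j$ either, every element of $G$ is a product of $rf_1$ commutators
of the form $[g,z_i]$. These lie in~$N$, so $N=G$.
\end{proof}

Every finite simple group is generated by two elements. So the theorem
includes the following case.

\begin{cor}
A product of a sequence of finite simple groups has the automatic
continuity property if and only if their ranks tend to infinity. \qed
\end{cor}

\begin{rem}
The bound on the number of generators cannot be dropped. We use a
standard construction of perfect groups of large commutator width
(cf.~\cite{HP}). Let $n\ge5$, let $p>n$ be a prime, and let $V$ be the
deleted permutation module of $\Alt(n)$ over~$\F_p$, with its invariant
symmetric form~$B$. Put $W=V\otimes\F_p^m$ and $Z=\Lambda^2\F_p^m$. The
alternating map
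$$
 W\times W\rarrow Z,\qquad
 (v\otimes e,\,v'\otimes e')\longmapsto B(v,v')\,e\wedge e'
$$
defines a central extension $R$ of $W$ by~$Z$. The group
$E_n=R\rtimes\Alt(n)$ is perfect, and its only simple quotient is
$\Alt(n)$.

The subgroup $Z$ is central in~$E_n$, so $E_n$ has at most $|E_n/Z|^2$
commutators. The logarithm of this number is linear in~$m$, while
$\log|Z|$ is quadratic. Choose $m$ so large that some element of $E_n$
is not a product of $n$ commutators. Then
$\prod_nE_n/\bigoplus_nE_n$ is not perfect. Thus $\prod_nE_n$ satisfies
condition~(3), but has a discontinuous character.
\end{rem}

\section{Finitely Generated Profinite Groups}

\subsection{Groups with a countable dense normal subgroup}
Now we no longer assume that the group is a product.

\begin{thm}\label{finitely-generated}
Let $G$ be a finitely generated profinite group that has a countable
dense normal subgroup~$F$. The following conditions are equivalent:

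\textup{(1)} $G$ has the strong automatic continuity property;

\textup{(2)} $G$ has the automatic continuity property;

\textup{(3)} for every open subgroup $U\subset G$, the group $U/U'$ is
finite, and for every~$r$ there are only finitely many open normal
subgroups of $U$ with a simple quotient of rank at most~$r$.
\end{thm}

\begin{proof}
Again, (1)\,$\Rightarrow$\,(2) is obvious.

(2)\,$\Rightarrow$\,(3): an open subgroup $U$ inherits the automatic
continuity property. Indeed, a homomorphism $\phi\colon U\rarrow H$
induces a homomorphism from $G$ to the wreath product
$H\wr\Sym(G/U)$, and $\phi$ is one of the coordinates of its
restriction to the normal core of~$U$.

The subgroup $U'$ is closed. An infinite abelian profinite metrizable
group has countably many continuous characters and uncountably many
abstract ones, so $U/U'$ is finite. If $U$ had infinitely many simple
quotients of bounded rank, then infinitely many of them would be
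nonabelian. The group $U$ would map onto their product, contrary to
Lemma~\ref{bounded-rank}.

(3)\,$\Rightarrow$\,(1): let $N\supset F$ be the kernel of a
homomorphism from $G$ to a group of weight less than~$\cont$. By
Theorem~\ref{criterion}(b), it suffices to show that $N=G$. Since $N$
is dense and $G'$ is open, we have $NG'=G$. By
Theorem~\ref{nikolov-segal}(c), it remains to prove that $NG_0=G$.

The third derived subgroup $U$ of $G$ is open by~(3). Its image in any
almost simple quotient of $G$ is the socle of that quotient. So
$U/(U\cap G_0)$ is a product $\prod_jS_j$ of at most countably many
finite nonabelian simple groups. Let $\pi\colon U\rarrow\prod_jS_j$ be
the projection. It is enough to show that the normal subgroup
$\overline N=\pi(N\cap U)$ is the whole product. For then $NG_0$
contains~$U$, so it is both open and dense in~$G$. Since $\overline N$
is dense, we only need to show that it contains an open subgroup. We
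may assume that there are infinitely many factors $S_1$, $S_2$,~\dots;
their ranks tend to infinity by~(3).

For an open subgroup $C\subset U$, choose $n(C)$ such that $\pi(C)$
contains $\prod_{j>n(C)}S_j$. We claim that, for any finite set $B$ of
indices greater than $n(C)$, some finite subgroup of $F\cap C$ maps
onto $\prod_{j\in B}S_j$. As $F\cap C$ is dense in~$C$, some finitely
generated subgroup $E\subset F\cap C$ does. The elements of $F$ have
open centralizers, as we saw in the proof of Theorem~\ref{criterion}.
So the center of $E$ has finite index, and $E'$ is finite by Schur's
theorem. The group $E'$ still maps onto the perfect group
$\prod_{j\in B}S_j$, which proves the claim.

Fix a base $V_1\supset V_2\supset\dotsb$ of open subgroups of~$U$. We
choose integers $n_0<n_1<\dotsb$ and finite subgroups
$E_m\subset F\cap U$, in the order $n_0$, $n_1$, $E_1$, $n_2$,
$E_2$,~\dots. Denote by $C_m$ the centralizer of
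$E_1\cup\dots\cup E_{m-2}$ in~$V_m$; this is an open subgroup. The
requirements for $m\ge1$ are as follows:
\begin{itemize}
\item $n_{m-1}\ge n(C_m)$, and $S_j$ has rank at least $r(m)$ for all
$j>n_{m-1}$;
\item $E_m\subset F\cap C_m$, and $E_m$ maps onto
$\prod_{j\in B_m}S_j$, where $B_m=\{j\mid n_{m-1}<j\le n_m\}$.
\end{itemize}
They can be met by the claim. Let $a_{m,i}$, $b_{m,i}\in E_m$,
$1\le i\le m$, be the elements given by Proposition~\ref{lifting} for
the surjection $E_m\rarrow\prod_{j\in B_m}S_j$.

Fix a parity, and let $m$ range over the positive integers of this
parity. The subgroups $E_m$ then commute pairwise and converge to~$1$.
So the products
$$
 a_x=\prod\nolimits_m a_{m,\langle x,m\rangle},\qquad
 b_x=\prod\nolimits_m b_{m,\langle x,m\rangle}
$$
converge in~$U$, and
$[a_y,b_x]=\prod_m[a_{m,\langle y,m\rangle},b_{m,\langle x,m\rangle}]$.
For $x\ne y$ only finitely many factors are nontrivial, so
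$[a_y,b_x]\in F$. By Lemma~\ref{pairs}, the element $c=[a_x,b_x]$
belongs to $N$ for some~$x$.

Let $j\in B_m$. For $m'\ne m$ of the same parity, the image of $E_{m'}$
in $S_j$ centralizes the image of~$E_m$, which is~$S_j$; so it is
trivial. Thus $c$ has the same image in $S_j$ as
$[a_{m,\langle x,m\rangle},b_{m,\langle x,m\rangle}]$. Denote by $P$
the product of the groups $S_j$ over all $j\in\bigcup_mB_m$. By
Proposition~\ref{lifting}(ii), every element of $P$ is a product of $M$
conjugates of the image of~$c$ in~$P$. Hence $\overline N$ projects
onto~$P$. Since $c$ is a commutator, it also follows that $P'=P$.
Viewing $P$ as a direct factor of $\prod_jS_j$, we conclude that
$$
 P=[P,P]=[\overline N,P]\subset\overline N.
$$
This holds for both parities. So $\overline N$ contains the open
subgroup $\prod_{j>n_0}S_j$.
\end{proof}

\subsection{Actions and representations}
The theorem recalled in Section~\ref{model} says that certain abstract
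\emph{morphisms} of modules are continuous. For our groups, small
abstract modules are themselves continuous.

\begin{cor}
Let $G$ be a compact group with the strong automatic continuity
property, such as $\prod_{n\ge5}\Alt(n)$. Then

\textup{(a)} every subgroup of index less than\/~$\cont$ in $G$ is
open, and every $G$-module of cardinality less than\/~$\cont$ is
smooth;

\textup{(b)} every action of $G$ by isometries of a separable metric
space, or by homeomorphisms of a compact metrizable space, is
continuous;

\textup{(c)} every unitary representation of the abstract group $G$ in
a separable Hilbert space is continuous, and hence is a Hilbert sum of
finite-dimensional representations.
\end{cor}

\begin{proof}
For an infinite set~$X$, the group $\Sym(X)$ with the topology of
pointwise convergence has weight~$|X|$. So all the stabilizers of an
action of $G$ on a set of cardinality less than~$\cont$ are open, which
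proves~(a). The isometry group of a separable metric space and the
homeomorphism group of a compact metrizable space are second countable
and act continuously, which proves~(b). Part~(c) follows from~(b) and
the Peter--Weyl theorem.
\end{proof}

For products of finite simple groups, part~(a) is due to
Thomas~\cite{Tho}.

\begin{rem}
We do not classify all compact groups with the automatic continuity
property. In particular, we do not know whether an infinite
pro-$p$-group can have it. Theorem~\ref{finitely-generated} gives no
such examples: by Theorem~\ref{nikolov-segal}(c), a finitely generated
pro-$p$-group with finite abelianization has no proper dense normal
subgroups. The Nottingham group and the pro-$2$ completion of the first
Grigorchuk group are natural test cases.
\end{rem}

\end{document}
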